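\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\F{\mathbb F}
\def\RR{\mathcal R}\def\TT{\mathcal T}\def\XX{\mathcal X}\def\MM{\mathcal M}
\def\Com{{\rm Com}}\def\VZ{{\rm VZ}}\def\Ker{{\rm Ker}}\def\Hom{{\rm Hom}}
\def\Mod{{\rm Mod}}\def\PMod{{\rm PMod}}\def\PSL{{\rm PSL}}\def\vcd{{\rm vcd}}

\title{Commensurability of Artin groups with quasi-projective groups\\ and with mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
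We solve Serre's problem on fundamental groups of algebraic varieties for the class of all Artin groups. An Artin group is the fundamental group of a smooth complex quasi-projective variety if and only if it is a direct product of free groups and of Artin groups of spherical or affine type. No other Artin group is even commensurable with such a fundamental group. We then determine all the Artin groups whose central quotient is commensurable, quasi-isometric or measure equivalent to the mapping class group of an orientable surface of complexity at least~$2$. Up to central cyclic factors, they are the groups of types $A_n$, $B_n$, $\widetilde A_{n-1}$, $\widetilde C_{n-1}$ with $n\ge3$, and the group of type~$D_4$.
\end{abstract}

\section{Introduction}

Fix a finite set $S$ and, for any two distinct elements $s,t\in S$, a label $m_{s,t}=m_{t,s}\in\{2,3,\dots,\infty\}$. These data are recorded in the \emph{Coxeter graph} $\Gamma$, which has vertex set $S$ and an edge labelled $m_{s,t}$ between $s$ and $t$ whenever $m_{s,t}\ge 3$. The \emph{Artin group} of $\Gamma$ is
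\[
A[\Gamma]=\langle\, S\mid \underbrace{sts\cdots}_{m_{s,t}}=\underbrace{tst\cdots}_{m_{s,t}}\ \text{ whenever } m_{s,t}\neq\infty\,\rangle .
\]
Adding the relations $s^2=1$ gives the \emph{Coxeter group} $W[\Gamma]$. We write $Z(G)$ for the center of a group $G$ and we set $\overline{A[\Gamma]}=A[\Gamma]/Z(A[\Gamma])$.

\medskip\noindent
The group $A[\Gamma]$ is the direct product of the Artin groups of the connected components of~$\Gamma$. A connected graph $\Gamma$ has \emph{spherical type} if $W[\Gamma]$ is finite, and \emph{affine type} if it is one of the graphs $\widetilde A_n$, $\widetilde B_n$, $\widetilde C_n$, $\widetilde D_n$, $\widetilde E_n$, $\widetilde F_4$, $\widetilde G_2$ of \cite{Bou}. Otherwise we call it \emph{indefinite}. We say that $\Gamma$ has \emph{free type} if all the labels $m_{s,t}$ are infinite, so that $A[\Gamma]$ is free.

\medskip\noindent
A braid group is at the same time an Artin group, the fundamental group of an algebraic variety, and a mapping class group. This paper determines which Artin groups share the last two features. We work up to \emph{commensurability}, that is, up to isomorphism of finite index subgroups.

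\medskip\noindent
A group is \emph{quasi-projective} if it is the fundamental group of a smooth connected complex quasi-projective variety. The problem of recognizing these groups goes back to Serre. Free groups are quasi-projective, and so are the Artin groups of spherical type \cite{Bri} and of affine type~\cite{Ngu}. In the other direction, we know of the following results.
\begin{itemize}
\item Kapovich and Millson \cite{KM} constructed infinitely many Artin groups that are not quasi-projective.
\item Dimca, Papadima and Suciu \cite{DPS} proved that a right-angled Artin group is quasi-projective if and only if it is a product of free groups. For general Artin groups they solved the problem at the level of Malcev Lie algebras. This gives no information when, for instance, $\Gamma$ is connected and all its edges have odd labels.
\item Artal Bartolo, Cogolludo-Agust\'in and Matei \cite{ACM11} obtained further obstructions from pencils.
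\item Blasco-Garc\'ia and Cogolludo-Agust\'in \cite{BC} solved the problem when all the finite labels are even.
\end{itemize}
To our knowledge the general case has remained open.

\medskip\noindent
Let $\Sigma=\Sigma_{g,n}$ be the orientable surface of genus $g$ with $n$ punctures, and let $\xi(\Sigma)=3g-3+n$ be its \emph{complexity}. We denote by $\Mod(\Sigma)$, $\PMod(\Sigma)$ and $\Mod^*(\Sigma)$ the mapping class group, the pure mapping class group and the extended mapping class group. Paris \cite{Par} expressed the belief that mapping class groups are in general not Artin groups. Up to commensurability, the following is known.
\begin{itemize}
\item If $\Gamma$ is $A_n$, $B_n$, $\widetilde A_{n-1}$ or $\widetilde C_{n-1}$, with $n\ge3$, then $\overline{A[\Gamma]}$ is a finite index subgroup of $\Mod(\Sigma_{0,n+2})$ \cite{CC}. Moreover, $\overline{A[D_4]}\simeq\PMod(\Sigma_{1,3})$ \cite{LP}.
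\item Clay, Leininger and Margalit \cite{CLM} showed that, apart from small surfaces, mapping class groups are not commensurable with right-angled Artin groups.
\item Cumplido and Paris \cite{CP} compared the Artin groups of spherical type with the braid groups, which settles the case of spherical type and genus $0$. Soroko \cite{Sor} compared $F_4$ and $H_4$ with $D_4$. It is reported in \cite{CP} that Hamenst\"adt treats $E_6$.
\end{itemize}

\noindent
Our approach to mapping class groups rests on the main idea of \cite{CP}. Recall that the \emph{abstract commensurator} $\Com(G)$ is the group of isomorphisms between finite index subgroups of $G$, two of them being identified if they agree on a finite index subgroup. Conjugation defines a homomorphism $G\to\Com(G)$. Its kernel is the \emph{virtual center} $\VZ(G)$, formed by the elements whose centralizer has finite index. If $\VZ(G)$ is trivial and $G$ is commensurable with $\Mod(\Sigma)$, then the whole group $G$ embeds in $\Com(\Mod(\Sigma))$, which is in general $\Mod^*(\Sigma)$. The Artin relations, which are lost in finite index subgroups, can then be used to contradict this embedding.

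\section{Statements}

Our first result answers Serre's problem for Artin groups. It will be proved in Section~\ref{sec:qp}.

\begin{theorem}\label{thm:qp}
Let $\Gamma$ be a Coxeter graph. The following are equivalent.
\begin{itemize}
\item[(1)] $A[\Gamma]$ is quasi-projective.
\item[(2)] $A[\Gamma]$ is commensurable with a quasi-projective group.
\item[(3)] Every connected component of $\Gamma$ has spherical, affine or free type.
\end{itemize}
When these conditions hold, $A[\Gamma]$ is the fundamental group of an aspherical smooth affine variety.
\end{theorem}

\noindent
Mapping class groups are virtually quasi-projective. So a slightly stronger form of Theorem~\ref{thm:qp} reduces our second question to the spherical and affine types. This reduction is done in Section~\ref{sec:red}, and the next theorem is proved in Section~\ref{sec:mcg}. An isolated vertex of $\Gamma$ only contributes a central factor $\Z$, so it has no effect on $\overline{A[\Gamma]}$.

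\begin{theorem}\label{thm:mcg}
Let $\Gamma$ be a Coxeter graph without isolated vertices, and let $\Sigma$ be a surface of complexity $d\ge2$. The following are equivalent.
\begin{itemize}
\item[(1)] $\overline{A[\Gamma]}$ is commensurable with $\Mod(\Sigma)$.
\item[(2)] $\overline{A[\Gamma]}$ is quasi-isometric to $\Mod(\Sigma)$.
\item[(3)] $\overline{A[\Gamma]}$ is measure equivalent to $\Mod(\Sigma)$.
\item[(4)] Either $\Gamma\in\{A_{d+1},B_{d+1},\widetilde A_d,\widetilde C_d\}$ and $\Sigma\in\{\Sigma_{0,d+3},\Sigma_{1,2},\Sigma_{2,0}\}$, or $\Gamma=D_4$ and $\Sigma=\Sigma_{1,3}$.
\end{itemize}
\end{theorem}

\noindent
In Part (4), the surface $\Sigma_{1,2}$ occurs only for $d=2$, and $\Sigma_{2,0}$ only for $d=3$. We also get information on the Artin groups themselves.

\begin{corollary}\label{cor:boundary}\hfill
\begin{itemize}
\item[(1)] Consider an orientable surface of genus $g$ with $n$ punctures and $b$ boundary components, where $3g-3+n+b\ge2$. If its mapping class group is commensurable with an Artin group, then $g=0$ or $(g,n+b)\in\{(1,2),(1,3),(2,0)\}$.
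\item[(2)] Let $n\ge3$. An Artin group $A[\Gamma]$ is commensurable with the braid group $A[A_n]$ if and only if $\Gamma$ is $A_n$, $B_n$, $\widetilde A_{n-1}\sqcup A_1$ or $\widetilde C_{n-1}\sqcup A_1$.
\end{itemize}
\end{corollary}

\noindent
Theorem~\ref{thm:qp} is proved as follows. An indefinite Coxeter group virtually acts on a tree, and this gives a virtual epimorphism onto a free group \cite{CLR,DJ,MV}. On a quasi-projective group, such an epimorphism factors through a fibration over a curve, and the group of the fiber is finitely generated. We show that this last group must die in the Coxeter group, and then in a larger quotient of the Artin group. This forces a copy of $\Z^2$ into a Fuchsian group. The same trees were used by Py \cite{Py} to study homomorphisms from compact K\"ahler groups to Coxeter groups.

\medskip\noindent
For Theorem~\ref{thm:mcg} we embed $\overline{A[\Gamma]}$ in $\Mod^*(\Sigma)$ as in \cite{CP}. There the embedding is excluded by listing permutation representations and finding generalized torsion in their kernels. Here we show instead that the standard generators are roots of powers of Dehn twists, and we read the Artin relations on the surface. Recognizing twists inside abelian subgroups of maximal rank, and using the adjacency of curves in a pants decomposition, are classical techniques; see \cite{Iva97,BM}. Two graphs, $\widetilde B_3$ and $\widetilde G_2$, pass all these local tests, and we exclude them with a finite permutation representation. No computer calculation is needed.

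\medskip\noindent
We do not decide whether two Artin groups outside the list of Theorem~\ref{thm:mcg} are commensurable with each other.

\section{A result on Coxeter groups}\label{sec:cox}

In this section $\Gamma$ is connected and indefinite, $W=W[\Gamma]$, and $\RR$ is the set of \emph{reflections} of $W$, that is, of conjugates of elements of $S$. Let $E$ be the canonical real representation of $W$. It has a basis $(\alpha_s)_{s\in S}$ of unit vectors for an invariant bilinear form, with $\langle\alpha_s,\alpha_t\rangle=-\cos(\pi/m_{s,t})$. Let $\overline E$ be the quotient of $E$ by the radical of this form.

\begin{theorem}[\cite{Vin,BH}, see also \cite{Cor}]\label{thm:dense}
We have $\dim\overline E\ge3$, the homomorphism $W\to{\rm O}(\overline E)$ is injective, and its image is Zariski dense.
\end{theorem}

\noindent
In particular, every finite index subgroup of $W$ acts absolutely irreducibly on $\overline E$, and $W$ is not virtually abelian. Each reflection $r$ has a $(-1)$-eigenline $\ell_r$ in $\overline E$, and $w\ell_r=\ell_{wrw^{-1}}$.

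\begin{lemma}\label{lem:cox}
Let $V$ be a finite index subgroup of $W$.
\begin{itemize}
\item[(1)] $\VZ(W)=\{1\}$.
\item[(2)] Every orbit of $V$ acting by conjugation on $\RR$ is infinite.
\item[(3)] A normal subgroup of $V$ that centralizes a reflection is trivial.
\end{itemize}
\end{lemma}

\begin{proof}
An element of $\VZ(W)$ acts on $\overline E$ as a scalar, hence it is central. The center of an infinite irreducible Coxeter group is trivial \cite{Bou}, which gives (1). If a reflection $r$ had a finite orbit, then a finite index subgroup would preserve $\ell_r$. This gives (2).

Let $N$ be a normal subgroup of $V$ that centralizes $r$. Then $N$ centralizes $vrv^{-1}$ for all $v\in V$, so it acts by $\pm1$ on each line $v\ell_r$. These lines span $\overline E$, hence $N$ is finite. Being normal in $V$, it lies in $\VZ(W)$, and (3) follows from (1).
\end{proof}

\noindent
It is known that $W$ virtually surjects onto a non-abelian free group \cite{MV}. We need some control on the kernel.

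\begin{proposition}\label{prop:tree}
Let $U$ be a finite index subgroup of $W$. There are a finite index subgroup $V$ of $U$ and an epimorphism $\psi\colon V\to F$ onto a free group of finite rank at least $2$ such that $\Ker(\psi)$ contains no non-trivial finitely generated normal subgroup of $V$.
\end{proposition}

\begin{proof}
Let $R$ be the ring generated by the algebraic integers $2\cos(\pi/m_{s,t})$. The group $W$ acts faithfully on $L=\bigoplus_s R\alpha_s$, which is free abelian of finite rank. Let $V_0$ be the kernel of the action on $L/3L$. It is a normal subgroup of finite index, and it is torsion-free by Minkowski's lemma. Fix $s\in S$. As $2\alpha_s\notin 3L$, no element of $V_0$ sends $\alpha_s$ to $-\alpha_s$.

\medskip\noindent
We use the tree of \cite{DJ}; see also \cite[Chapter 14]{Dav}. The fixed set of a reflection in the Davis complex is called its \emph{wall}. It is connected and it separates the complex into two half-spaces. The walls of $r$ and $r'$ meet if and only if $rr'$ has finite order.

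Let $\MM=\{vsv^{-1}\mid v\in V_0\}$. If $r,r'\in\MM$ are distinct, then $rr'$ is a non-trivial element of $V_0$, so their walls are disjoint. Hence the walls of the elements of $\MM$ are the edges of a tree $\XX$, whose vertices are the components of the complement of these walls. The group $W_0=\langle V_0,s\rangle$ acts on $\XX$. The subgroup $V_0$ acts transitively on the edges and without inversion. An element that fixes an edge centralizes the corresponding reflection.

\begin{claim}\label{cl:valence}
$W_0$ is transitive on the vertices of $\XX$, and their valence is at least $3$ (possibly infinite).
\end{claim}

\noindent{\it Proof of Claim~\ref{cl:valence}.}
The element $s$ inverts an edge, which gives the transitivity. By Lemma~\ref{lem:cox}\,(2) there are infinitely many edges, so the valence is at least $2$. By Lemma~\ref{lem:cox}\,(3), $V_0$ acts faithfully on $\XX$. If the valence were $2$, then $V_0$ would embed in the infinite dihedral group and $W$ would be virtually abelian. This proves Claim~\ref{cl:valence}.

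\medskip\noindent
Choose three edges at a common vertex, corresponding to reflections $r_1,r_2,r_3$. Since $W$ is residually finite, it has a finite index normal subgroup $V\subset U\cap V_0$ such that $r_1,r_2,r_3$ are distinct in $W/V$. The three edges then lie in different $V$-orbits.

The quotient $Y=V\backslash\XX$ is a finite graph, and $W_0$ acts transitively on its vertices. So all of them have valence at least $3$, and $F=\pi_1(Y)$ has rank at least $2$. Bass--Serre theory \cite{Ser} provides an epimorphism $\psi\colon V\to F$ that kills all vertex stabilizers. The infinite group $F$ acts freely on the vertices of $\Ker(\psi)\backslash\XX$, so this graph is infinite.

\begin{claim}\label{cl:minimal}
The only non-empty $V$-invariant subtree of $\XX$ is $\XX$.
\end{claim}

\noindent{\it Proof of Claim~\ref{cl:minimal}.}
As $Y$ is finite, the distance to an invariant subtree is bounded on $\XX$. As $\XX$ has no leaf, the distance to a proper subtree is unbounded. This proves Claim~\ref{cl:minimal}.

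\medskip\noindent
Let $N\subset\Ker(\psi)$ be a finitely generated normal subgroup of $V$. Suppose that $N$ fixes no vertex. Then it has a unique minimal invariant subtree, on which it acts with finite quotient \cite[Section 7]{Bas}. This subtree is $V$-invariant, so it equals $\XX$. This is impossible because $\Ker(\psi)\backslash\XX$ is infinite.

Hence the subtree fixed by $N$ is non-empty. It is $V$-invariant, so it equals $\XX$. In particular $N$ centralizes $s$, and $N=\{1\}$ by Lemma~\ref{lem:cox}\,(3).
\end{proof}

\section{Quasi-projective Artin groups}\label{sec:qp}

Finite index subgroups and finite direct products of quasi-projective groups are quasi-projective. The only other fact we need about these groups is the following lemma. It is known (compare \cite{Cat}), and we recall how it follows from a theorem of Arapura.

\begin{lemma}\label{lem:pencil}
Let $H$ be a quasi-projective group and let $\psi\colon H\to F$ be an epimorphism onto a free group of finite rank at least $2$. Then $\Ker(\psi)$ contains a finitely generated normal subgroup $K$ of $H$ such that $H/K$ has no subgroup isomorphic to $\Z^2$.
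\end{lemma}

\begin{proof}
Write $H=\pi_1(X)$ with $X$ smooth and quasi-projective, and let $\mathcal V$ be the variety of characters $\rho\in\Hom(H,\C^*)$ such that $H^1(H;\C_\rho)\ne0$. Arapura's theorem \cite{Ara} (see also \cite{DPS,ACM13}) describes the irreducible components of $\mathcal V$ that have positive dimension and contain the trivial character. Each of them is equal to $f^*\Hom(\pi_1(C),\C^*)$, where $f\colon X\to C$ is a surjective morphism with connected generic fiber onto a smooth curve with $\chi(C)<0$.

For every character $\rho$ of $F$, the space $H^1(F;\C_\rho)$ is non-zero and injects in $H^1(H;\C_{\rho\circ\psi})$. So the torus $\psi^*\Hom(F,\C^*)$ lies in one of these components. Let $f\colon X\to C$ be the corresponding morphism, and let $K$ be the image in $H$ of the fundamental group of a generic fiber. This group is finitely generated.

Over the complement $C_0$ of a finite subset of $C$, the map $f$ is a locally trivial fibration. The group $H$ is the quotient of $\pi_1(f^{-1}(C_0))$ by the meridians of the components of the removed fibers. Hence $K$ is normal, and $H/K$ is the quotient of $\pi_1(C_0)$ by positive powers of the loops around the removed points. So $H/K$ is the fundamental group of an orientable $2$-orbifold with underlying surface $C$. Its Euler characteristic is at most $\chi(C)<0$, thus $H/K$ is Fuchsian and does not contain $\Z^2$.

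Finally, $K\subset\Ker(f_*)$, so every character of $F$ vanishes on $\psi(K)$. Then $\psi(K)$ is a finitely generated normal subgroup of infinite index in $F$, and it is trivial by Schreier's theorem.
\end{proof}

\noindent
Let $\Gamma$ be any Coxeter graph, let $W=W[\Gamma]$, and let $\RR$ be the set of reflections. Let $\Z[\RR]$ be the free abelian group with basis $(e_r)_{r\in\RR}$, on which $W$ acts by $w\cdot e_r=e_{wrw^{-1}}$. We use the classical homomorphism
\[
\lambda\colon A[\Gamma]\longrightarrow \Z[\RR]\rtimes W,\qquad \lambda(s)=(e_s,s),
\]
which goes back to Tits \cite{Tit}. It is well defined because a reduced word for $w\in W$ is sent to $(\sum e_r,w)$, where $r$ runs over the inversions of $w$.

Let $I\subset S$ generate a finite subgroup $W_I$ of $W$. Let $\Delta_I\in A[\Gamma]$ be the element defined by a reduced word for the longest element of $W_I$. Then $z_I=\Delta_I^2$ commutes with every element of $I$ \cite{BS}, and
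\begin{equation}\label{eq:lambda}
\lambda(z_I)=(2v_I,1),\qquad\text{where } v_I=\sum_{r\in\RR\cap W_I}e_r .
\end{equation}
For example, $z_{\{s\}}=s^2$ and $z_{\{s,t\}}=(st)^{m_{s,t}}$.

\medskip\noindent
We say that a normal subgroup $N$ of a group $G$ is \emph{negligible} if $N\cap\VZ(G)$ has finite index in $N$.

\begin{proposition}\label{prop:qp}
Let $\Gamma$ be a Coxeter graph and let $N$ be a negligible normal subgroup of $A[\Gamma]$. If $A[\Gamma]/N$ is commensurable with a quasi-projective group, then every connected component of $\Gamma$ has spherical, affine or free type.
\end{proposition}

\begin{proof}
Suppose that a component $\Gamma_1$ is indefinite and not of free type. Let $W=W[\Gamma_1]$, with set of reflections $\RR$. We still denote by $\lambda\colon A[\Gamma]\to\Z[\RR]\rtimes W$ the projection onto $A[\Gamma_1]$ followed by the homomorphism above. Let $\theta\colon A[\Gamma]\to W$ be its second coordinate.

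By Parts (1) and (2) of Lemma~\ref{lem:cox}, the image of $\lambda$ has trivial virtual center. Hence $\lambda$ kills $N\cap\VZ(A[\Gamma])$. So $\lambda(N)$ is a finite normal subgroup of this image, and it is trivial as well. Thus $\lambda$ and $\theta$ are defined on $A[\Gamma]/N$.

\medskip\noindent
Let $H$ be a quasi-projective subgroup of finite index in $A[\Gamma]/N$. Apply Proposition~\ref{prop:tree} to $U=\theta(H)$ to get $V$ and $\psi$. After replacing $H$ by $H\cap\theta^{-1}(V)$, we have $\theta(H)=V$. Let $K$ be the subgroup given by Lemma~\ref{lem:pencil} for $\psi\circ\theta\colon H\to F$.

The group $\theta(K)$ is finitely generated, normal in $V$ and contained in $\Ker(\psi)$, so it is trivial. Then $\lambda(K)$ is a finitely generated $V$-invariant subgroup of $\Z[\RR]$. The union of the supports of its elements is a finite $V$-invariant set of reflections, which is empty by Lemma~\ref{lem:cox}\,(2). Therefore $\lambda(K)$ is trivial, and $\lambda|_H$ factors through $H/K$.

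\medskip\noindent
As $\Gamma_1$ does not have free type, it has two distinct vertices $s,t$ with $m_{s,t}<\infty$. The elements $z_{\{s\}}$ and $z_{\{s,t\}}$ commute. By (\ref{eq:lambda}) their images under $\lambda$ are linearly independent. Suitable powers of these elements lie in $H$, and they generate a copy of $\Z^2$ in $H/K$. This contradicts Lemma~\ref{lem:pencil}.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:qp}.}
Clearly (1) implies (2), and (2) implies (3) by Proposition~\ref{prop:qp}. It remains to realize each of the three types by an aspherical smooth affine variety.

For the free type we take the complement of a finite subset of $\C$. For the spherical type we take the quotient by $W[\Gamma]$ of the complement of the complexified reflection hyperplanes \cite{Bri,Del}. For the affine type, the same construction, applied to the affine reflection hyperplanes, gives an aspherical manifold with fundamental group $A[\Gamma]$ \cite{Ngu,PS}. Dividing first by the translation lattice, we see that it is the quotient, by a free algebraic action of the finite Weyl group, of the complement of finitely many hypersurfaces in an algebraic torus. So it is a smooth affine variety. \qed

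\section{Reduction to the spherical and affine types}\label{sec:red}

We first collect known facts about these two types.

\begin{lemma}\label{lem:facts}
Let $\Gamma$ be a connected graph of spherical or affine type with $d+1$ vertices.
\begin{itemize}
\item[(1)] $\VZ(A[\Gamma])=Z(A[\Gamma])$, and $\overline{A[\Gamma]}$ has trivial virtual center.
\item[(2)] $\vcd(\overline{A[\Gamma]})\le d$.
\item[(3)] If $\Gamma$ has affine type, then $A[\Gamma]$ has trivial center and Euler characteristic $(-1)^d$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\Gamma$ has spherical type. Then (1) is proved in \cite[Section 3]{CP}. It is also shown there that a finite index subgroup of $\overline{A[\Gamma]}$ is the fundamental group of the projectivized complement of the reflection hyperplanes. This is an affine variety of dimension $d$, which is aspherical by \cite{Del}. This gives (2).

Suppose that $\Gamma$ has affine type. By \cite{Sal,PS}, $A[\Gamma]$ has a classifying complex with one cell of dimension $|I|$ for each proper subset $I$ of $S$. It has dimension $d$ and Euler characteristic $(-1)^d\neq0$. By Gottlieb's theorem \cite{Got}, every finite index subgroup of $A[\Gamma]$ has trivial center. An element of the virtual center is central in its own centralizer, so $\VZ(A[\Gamma])=\{1\}$.
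\end{proof}

\noindent
Let $\Gamma$ be as in Lemma~\ref{lem:facts}. A \emph{tube} is a non-empty proper subset of $S$ that spans a connected subgraph. Every tube generates a finite subgroup of $W[\Gamma]$. Two tubes are \emph{compatible} if one contains the other, or if they are disjoint and no edge joins them. In that case the corresponding elements $z_I$ commute. A \emph{tubing} is a set of pairwise compatible tubes.

We recall the elementary properties of tubings from \cite{CD,MP}. If $U$ is a tube or $U=S$, and if $x,y\in U$ are distinct, we denote by $U(x,y)$ the connected component of $U\setminus\{y\}$ that contains $x$.
\begin{itemize}
\item A maximal tubing $\TT$ has $d$ elements. Each $U\in\TT\cup\{S\}$ has exactly one vertex $x_U$ that belongs to no smaller tube of $\TT$.
\item Let $I\in\TT$, and let $U$ be the smallest element of $\TT\cup\{S\}$ that strictly contains $I$. Then $I=U(x_I,x_U)$. Replacing $I$ by $I'=U(x_U,x_I)$ gives another maximal tubing. We call $I'$ the \emph{flip} of $I$ in $\TT$.
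\item For all $U,x,y$ as above, $U(y,x)$ is the flip of $U(x,y)$ in some maximal tubing.
\end{itemize}

\begin{lemma}\label{lem:indep}
Let $I_1,\dots,I_p$ be distinct tubes. If $z_{I_1}^{n_1}\cdots z_{I_p}^{n_p}$ is trivial in $\overline{A[\Gamma]}$, then $n_1=\dots=n_p=0$. In particular, each maximal tubing gives a subgroup of $\overline{A[\Gamma]}$ isomorphic to $\Z^d$.
\end{lemma}

\begin{proof}
In $A[\Gamma]$ the product is central. So it is trivial in the affine case, and its square is a power of $z_S$ in the spherical case \cite{BS}. By (\ref{eq:lambda}), it suffices to show that the vectors $v_I$ are linearly independent, where $I$ runs over the connected subsets with $W_I$ finite.

Number the vertices $s_1,\dots,s_k$ of $I$ so that every initial segment is connected. The root $s_k\cdots s_2(\alpha_{s_1})$ has support $I$, so its reflection belongs to $W_J$ if and only if $I\subset J$. The independence follows by triangularity.
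\end{proof}

\noindent
We will use the following facts on a surface $\Sigma$ with $\xi(\Sigma)\ge2$; see \cite{FM,Iva92} when no other reference is given.
\begin{itemize}
\item[(M1)] $\Mod(\Sigma)$ has a torsion-free quasi-projective subgroup of finite index, given by a moduli space of curves with level structure.
\item[(M2)] A torsion-free finite index subgroup of $\Mod(\Sigma)$ has trivial center and contains a pseudo-Anosov element. The centralizer of such an element is virtually cyclic.
\item[(M3)] The maximal rank of a free abelian subgroup of $\Mod(\Sigma)$ is $\xi(\Sigma)$ \cite{BLM}. By Harer's formula \cite{Har}, $\vcd(\Mod(\Sigma))=\xi(\Sigma)$ if and only if $\Sigma$ has genus at most $1$ or $\Sigma=\Sigma_{2,0}$.
\item[(M4)] $\Mod(\Sigma_{1,2})$ is commensurable with $\Mod(\Sigma_{0,5})$, and $\Mod(\Sigma_{2,0})$ with $\Mod(\Sigma_{0,6})$. There are no other commensurabilities between these groups for distinct surfaces \cite{Kid}.
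\item[(M5)] If $\Sigma=\Sigma_{0,n}$ with $n\ge5$, or $\Sigma=\Sigma_{1,n}$ with $n\ge3$, then conjugation gives an isomorphism $\Mod^*(\Sigma)\to\Com(\Mod(\Sigma))$ \cite{Kor}.
\end{itemize}

\begin{proposition}\label{prop:red}
Let $\Gamma$ be a Coxeter graph, let $N$ be a negligible normal subgroup of $A[\Gamma]$, and let $\Sigma$ be a surface with $\xi(\Sigma)\ge2$. Suppose that $A[\Gamma]/N$ is commensurable with $\Mod(\Sigma)$. Then $\Gamma$ has exactly one component $\Gamma_0$ with more than one vertex, and the following hold.
\begin{itemize}
\item[(1)] $\Gamma_0$ has spherical or affine type, and it has $\xi(\Sigma)+1$ vertices.
\item[(2)] $\overline{A[\Gamma_0]}$ is commensurable with $\Mod(\Sigma)$.
\item[(3)] $\Sigma$ has genus at most $1$, or $\Sigma=\Sigma_{2,0}$.
\end{itemize}
\end{proposition}

\begin{proof}
Set $A=A[\Gamma]$ and $\overline A=A/Z(A)$. By (M1) and Proposition~\ref{prop:qp}, all the components $\Gamma_i$ of $\Gamma$ have spherical, affine or free type. By Lemma~\ref{lem:facts} it follows that $\VZ(A)=Z(A)$ and $\VZ(\overline A)=\{1\}$. The image of $N$ in $\overline A$ is a finite normal subgroup, hence $N\subset Z(A)$.

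Let $U$ be a torsion-free finite index subgroup of $A/N$ that is isomorphic to a finite index subgroup of $\Mod(\Sigma)$. By (M2) it has trivial center, so it injects in $\overline A$. Thus $\overline A=\prod_i\overline{A[\Gamma_i]}$ is commensurable with $\Mod(\Sigma)$.

Every component with more than one vertex gives an infinite factor. Suppose that there are two such components. Then a finite index subgroup of $\Mod(\Sigma)$ is a direct product of two non-trivial torsion-free groups, and the centralizer of each of its elements contains $\Z^2$. This contradicts (M2). So there is exactly one such component $\Gamma_0$, and (2) holds. It does not have free type, since $\Mod(\Sigma)$ contains $\Z^2$.

Let $d+1$ be the number of vertices of $\Gamma_0$. Lemmas~\ref{lem:facts} and~\ref{lem:indep} and (M3) give
\[
d\le\xi(\Sigma)\le\vcd(\Mod(\Sigma))\le d .
\]
This proves (1) and (3).
\end{proof}

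\section{Comparison with mapping class groups}\label{sec:mcg}

Until the proof of Theorem~\ref{thm:mcg}, we assume that $\Gamma$ is connected, of spherical or affine type, with $d+1\ge3$ vertices, and that $G=\overline{A[\Gamma]}$ is commensurable with $\Mod(\Sigma)$. By Proposition~\ref{prop:red} and (M4) we may take $\Sigma=\Sigma_{0,d+3}$, or $\Sigma=\Sigma_{1,d}$ with $d\ge3$. We denote by $T_c$ the Dehn twist about a curve $c$.

\begin{lemma}\label{lem:embed}
The group $G$ embeds in $\Mod^*(\Sigma)$ as a finite index subgroup.
\end{lemma}

\begin{proof}
This is the argument of \cite{CP}. An isomorphism $f$ between finite index subgroups of $G$ and $\Mod(\Sigma)$ identifies $\Com(G)$ with $\Com(\Mod(\Sigma))$, which is $\Mod^*(\Sigma)$ by (M5). By Lemma~\ref{lem:facts}, $G$ injects in $\Com(G)$. The resulting embedding extends $f$, so its image has finite index.
\end{proof}

\noindent
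From now on we regard the generators $s\in S$ and the elements $z_I$ as mapping classes.

\begin{lemma}\label{lem:twist}
For every tube $I$ there is a curve $c_I$ such that $z_I$ and $T_{c_I}$ have a common non-trivial power. If $\TT$ is a maximal tubing, then the curves $c_I$, $I\in\TT$, form a pants decomposition. If $I'$ is the flip of $I$ in $\TT$, then $c_{I'}$ intersects $c_I$.
\end{lemma}

\begin{proof}
We say that two mapping classes \emph{almost commute} if they have non-zero powers that commute. Let $\TT$ be a maximal tubing. For $I\in\TT$, the element $z_{I'}$ commutes with $z_J$ for all $J\in\TT\setminus\{I\}$. It does not almost commute with $z_I$. Otherwise Lemma~\ref{lem:indep} would give a free abelian subgroup of rank $d+1>\xi(\Sigma)$.

\medskip\noindent
Let $L\simeq\Z^d$ be the group generated by the $z_I$, $I\in\TT$. By \cite{BLM}, there is a multicurve $\sigma$ such that a finite index subgroup of $L$ lies in a free abelian group $L'$ with a basis $f_1,\dots,f_p$ of the following form. It consists of the twists about the curves of $\sigma$ and, for some of the components $Y$ of $\Sigma\setminus\sigma$, of one mapping class supported in $Y$ and pseudo-Anosov on $Y$. We have $p\le\xi(\Sigma)=d$. So $p=d$ and $L\otimes\Q=L'\otimes\Q$.

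Suppose that $h$ almost commutes with $f=\prod f_i^{n_i}$. Then a power of $h$ preserves each curve of the canonical reduction system of $f$ and each complementary component. Centralizers of pseudo-Anosov classes are virtually cyclic, hence $h$ almost commutes with every $f_i$ such that $n_i\ne0$. Therefore the elements of $L'$ that almost commute with $h$ form the intersection of $L'$ with a coordinate subspace for the basis $(f_i)$.

Taking $h=z_{I'}$, we see that the hyperplane spanned by the $z_J$, $J\in\TT\setminus\{I\}$, is a coordinate hyperplane. This holds for every $I\in\TT$. Intersecting these hyperplanes, we conclude that each $z_I$ spans a coordinate line.

\medskip\noindent
Suppose that $z_I$ corresponds to a class $f_i$ that is pseudo-Anosov on a component $Y$. As $d\ge2$, the boundary of $Y$ contains a curve $c$ of $\sigma$, and $T_c$ corresponds to $z_J$ for some $J\ne I$. The element $z_{J'}$ commutes with $z_I$, so one of its powers preserves $c$. Then $z_{J'}$ almost commutes with $z_J$, which is a contradiction.

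Hence all the $f_i$ are twists and $\sigma$ is a pants decomposition. Every tube lies in a maximal tubing, so $c_I$ is defined for all $I$. Finally, $c_I$ and $c_{I'}$ intersect because $z_I$ and $z_{I'}$ do not almost commute.
\end{proof}

\noindent
Distinct compatible tubes thus give distinct disjoint curves, and $c_{U(x,y)}$ always intersects $c_{U(y,x)}$. For $s\in S$ we write $c_s=c_{\{s\}}$, and we define $q_s\in\Q\setminus\{0\}$ by $s^k=T_{c_s}^{kq_s}$ for a suitable $k\ge1$. The class $s$ preserves the orientation, since it commutes with a non-trivial power of a twist.

The \emph{dual graph} of a pants decomposition has a vertex for each pair of pants and an edge for each curve. Its vertices have valence at most $3$, and its first Betti number is the genus of $\Sigma$. Two curves are \emph{adjacent} if the corresponding edges share a vertex.

\begin{lemma}\label{lem:branch}
Suppose that $\Gamma$ is a tree with a vertex $b$ having three distinct neighbors $a_1,a_2,a_3$. Then $S=\{b,a_1,a_2,a_3\}$, and $c_{a_1},c_{a_2},c_{a_3}$ form a pants decomposition in which they are pairwise adjacent. In particular, $\Gamma$ is none of $D_n$ $(n\ge5)$, $E_n$, $\widetilde B_n$ $(n\ge4)$, $\widetilde D_n$, $\widetilde E_n$.
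\end{lemma}

\begin{proof}
Let $I,J$ be distinct tubes of a maximal tubing. The curve $c_{I'}$ lies in the union of the pairs of pants next to $c_I$, and similarly for $c_{J'}$. So, if $c_{I'}$ intersects $c_{J'}$, then $c_I$ and $c_J$ are adjacent.

Let $D=\{b,a_1,a_2,a_3\}$ and $D_i=D\setminus\{a_i\}$. If $D\ne S$, choose a vertex $e\notin D$ joined to $D$, and set $D^+=D\cup\{e\}$. Take a maximal tubing that contains $\{a_1\},\{a_2\},\{a_3\}$, together with $D$ and $D^+$ when these are tubes. The flip of $\{a_i\}$ is $D_i$. For $i\ne j$ we have $D_i=D(a_j,a_i)$ and $D_j=D(a_i,a_j)$. Hence $c_{a_i}$ and $c_{a_j}$ are adjacent.

\medskip\noindent
Suppose that $D\ne S$. The flip of $D$ is $D'=D^+(e,b)$. Fix $i\in\{1,2,3\}$.
\begin{itemize}
\item If $e$ is joined to $a_i$, then $D_i=D^+(b,a_i)$ and $D'=D^+(a_i,b)$.
\item Otherwise, for $U=D^+\setminus\{a_i\}$, we have $D_i=U(b,e)$ and $D'=U(e,b)$.
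\end{itemize}
In both cases $c_{D_i}$ intersects $c_{D'}$, so $c_{a_i}$ is adjacent to $c_D$.

The dual graph then contains four pairwise adjacent edges. They have no common vertex, because valences are at most $3$. So they form a triangle with one side doubled, and $\Sigma$ has genus at least $2$. This is a contradiction.
\end{proof}

\noindent
We now study the edges of $\Gamma$. Since $d\ge2$, their labels lie in $\{3,4,5,6\}$.

\begin{lemma}\label{lem:edge}
Let $\{s,t\}$ be an edge of $\Gamma$ with label $m$. Then $c_s$ and $c_t$ lie in a subsurface $Y$ that is a one-holed torus or a four-holed sphere. Set $\epsilon=1$ in the first case and $\epsilon=2$ in the second. Then $c_s$ and $c_t$ have geometric intersection number $\epsilon$, the numbers $k_s=\epsilon q_s$ and $k_t=\epsilon q_t$ are integers, and the following hold.
\begin{itemize}
\item[(1)] $m\ne5$. In particular, $\Gamma$ is neither $H_3$ nor $H_4$.
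\item[(2)] If $m=4$, then $k_sk_t=2$. If $m=6$, then $k_sk_t\in\{1,3\}$.
\item[(3)] If $m=3$, then either $Y$ is a one-holed torus and $q_s=q_t=\pm1$, or $Y$ is a disc with three punctures and $q_s=q_t=\pm\frac12$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a maximal tubing that contains $\{s\}$ and $\{s,t\}$. The flip of $\{s\}$ is $\{t\}$. Cutting $\Sigma$ along the $d-1$ curves $c_J$, $J\ne\{s\}$, leaves a single component $Y$ of complexity one, which contains $c_s$ and $c_t$. The classes $s$ and $t$ commute with all these $z_J$. So they preserve each $c_J$, and they preserve $Y$.

Hence $s$ and $t$ act on the curves of $Y$ through elements $\bar s,\bar t$ of $\PSL_2(\Z)$. A Dehn twist acts as the $\epsilon$-th power of a primitive parabolic element. So $\bar s$ is the $k_s$-th power of the primitive parabolic element that fixes $c_s$, and similarly for $\bar t$. Write the intersection number of $c_s$ and $c_t$ as $\epsilon j$, with $j\ge1$. The trace of $\bar s\bar t$ is $\pm(2-k_sk_tj^2)$.

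\medskip\noindent
Let $p=m$ if $m$ is odd and $p=m/2$ if $m$ is even. Then $(st)^p$ commutes with $s$ and $t$. As $\bar s$ and $\bar t$ have different fixed points, we get $(\bar s\bar t)^p=1$ and $\bar s\bar t\ne1$. It follows that $j=1$ and $k_sk_t\in\{1,2,3\}$. The order of $\bar s\bar t$ is $2$ if $k_sk_t=2$, and it is $3$ otherwise. This order divides $p$, which proves (1) and (2).

\medskip\noindent
Let $m=3$. Then $s$ and $t$ are conjugate in $\langle s,t\rangle$, so $k_s=k_t=\pm1$. Suppose that $Y$ is a four-holed sphere. The element $\bar s\bar t$ has order $3$, so it permutes cyclically the three partitions of the holes into two pairs. Hence $st$ permutes three of the holes cyclically. These three holes are punctures, because $st$ preserves each curve $c_J$ and a curve has only two sides. The fourth hole is not a puncture, because $d\ge2$. This proves (3).
\end{proof}

\noindent
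An edge with label $3$ will be called a \emph{torus edge} or a \emph{disc edge} according to the two cases of Part~(3). The curves of a torus edge are non-separating. Each curve of a disc edge bounds a twice-punctured disc.

\begin{lemma}\label{lem:F4}
Let $\{s,t\}$ be a torus edge and let $u\ne s$ be a neighbor of $t$ such that $\{s,t,u\}\ne S$. Then $c_u$ does not bound a twice-punctured disc. Consequently, $\Gamma$ is neither $F_4$ nor $\widetilde F_4$.
\end{lemma}

\begin{proof}
Take a maximal tubing that contains $\{t\}$, $\{s,t\}$ and $\{s,t,u\}$. Cut $\Sigma$ along all its curves except $c_t$ and $c_{\{s,t\}}$. The component $Y$ containing $c_t$ has complexity at most $2$, and it has non-empty boundary because $d\ge3$. The curves $c_s$ and $c_u$ intersect $c_t$ and are disjoint from the cutting curves, so they lie in $Y$. Hence $Y$ has positive genus. If $c_u$ bounded a twice-punctured disc, then $Y$ would have at least three holes and its complexity would be at least $3$. This proves the first assertion.

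The graphs $F_4$ and $\widetilde F_4$ contain a path $s_1,s_2,s_3,s_4$ with labels $3,4,3$. By Lemma~\ref{lem:edge}\,(2) we have $|q_{s_2}|\ne|q_{s_3}|$. So, after reversing the path if necessary, $\{s_1,s_2\}$ is a torus edge and $\{s_3,s_4\}$ is a disc edge. This contradicts the first assertion, applied to $(s,t,u)=(s_1,s_2,s_3)$.
\end{proof}

\noindent
In the two remaining cases we identify the embedding completely. Then we compute the index of its image by means of Euler characteristics. The Birman exact sequence gives
\begin{equation}\label{eq:euler}
\chi(\PMod(\Sigma_{0,5}))=(-1)(-2)=2,\qquad
\chi(\PMod(\Sigma_{1,3}))=\left(-\tfrac1{12}\right)(-1)(-2)=-\tfrac16 .
\end{equation}

\begin{lemma}\label{lem:B3}
The graph $\Gamma$ is not $\widetilde B_3$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma=\widetilde B_3$. Its vertices are $b,a_1,a_2,a_3$, and the edges $\{b,a_1\}$, $\{b,a_2\}$, $\{b,a_3\}$ have labels $3,3,4$. Write $c_i=c_{a_i}$. By Lemma~\ref{lem:branch}, the curves $c_1,c_2,c_3$ form a pants decomposition and are pairwise adjacent.

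\medskip\noindent
First let $\Sigma=\Sigma_{0,6}$. The dual graph is a tree, so the three edges share a vertex. Thus $c_1,c_2,c_3$ bound three disjoint twice-punctured discs. By Lemma~\ref{lem:edge}, the curve $c_b$ also bounds a twice-punctured disc, and it meets each $c_i$ in two points. Two curves in minimal position that meet in two points cut the sphere into four bigons, each containing a puncture. So the disc bounded by $c_b$ shares a puncture with each of the three disjoint discs, which is impossible.

\medskip\noindent
Now let $\Sigma=\Sigma_{1,3}$. The edges $\{b,a_1\}$ and $\{b,a_2\}$ have the same type, which is determined by $|q_b|$. They are torus edges, since $\Sigma$ does not contain two disjoint twice-punctured discs. So $c_1$ and $c_2$ cut $\Sigma$ into two annuli, with one and two punctures. By Lemma~\ref{lem:F4}, $c_3$ does not bound a twice-punctured disc. Therefore $c_1,c_2,c_3$ cut $\Sigma$ into three once-punctured annuli.

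The curve $c_b$ meets $c_1$ once, so it meets $c_3$ an odd number of times. By Lemma~\ref{lem:edge}, $c_b$ meets each $c_i$ exactly once, and $(q_b,q_{a_1},q_{a_2},q_{a_3})=\pm(1,1,1,2)$.

Each $a_i$ preserves the orientation and each of the curves $c_1,c_2,c_3$. So it preserves each annulus with its holes, and it is a product of twists about these curves. Hence $a_i=T_{c_i}^{q_{a_i}}$. As $b$ is conjugate to $a_1$, we obtain
\[
G=\langle T_{c_b},\,T_{c_1},\,T_{c_2},\,T_{c_3}^2\rangle\subset\PMod(\Sigma_{1,3}).
\]
By Lemma~\ref{lem:facts} we have $\chi(G)=-1$. By (\ref{eq:euler}), the index of $G$ in $\PMod(\Sigma_{1,3})$ is $6$.

\medskip\noindent
The classes of $c_1,c_2,c_3,c_b$ form a basis of $H_1(\Sigma;\F_2)$. We describe an element of $H^1(\Sigma;\F_2)$ by its values on this basis. The twist $T_c$ sends $\phi$ to $\phi+\phi(c)\langle\,\cdot\,,c\rangle$, so $G$ fixes $\phi=(0,0,1,0)$. Applying $T_{c_3}$, $T_{c_b}$ and $T_{c_1}$ successively gives $(0,0,1,1)$, $(1,1,0,1)$ and $(1,1,0,0)$. Pure mapping classes do not change the values on the peripheral loops, and there are only four classes with given peripheral values. So the orbit of $\phi$ has exactly four elements. Then $G$ lies in a subgroup of index $4$. This is a contradiction, since $4$ does not divide $6$.
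\end{proof}

\begin{lemma}\label{lem:G2}
The graph $\Gamma$ is not $\widetilde G_2$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma=\widetilde G_2$, which is a path $s_1,s_2,s_3$ with labels $3,6$. Then $\Sigma=\Sigma_{0,5}$. Each curve $c_{s_i}$ surrounds an arc joining two punctures, and we denote by $\sigma_i$ the half-twist along this arc. The curves $c_{s_1}$ and $c_{s_3}$ are distinct and disjoint, and each of them meets $c_{s_2}$ in two points. So the three arcs form an embedded chain through four punctures. The group $P=\langle\sigma_1,\sigma_2,\sigma_3\rangle$ is the stabilizer of the fifth puncture in $\Mod(\Sigma)$. It is the quotient of the braid group on four strands by the relation $(\sigma_1\sigma_2\sigma_3)^4=1$.

The classes $s_1$ and $s_3$ preserve the orientation and both curves $c_{s_1},c_{s_3}$, so they belong to $\langle\sigma_1,\sigma_3\rangle\simeq\Z^2$. Hence $s_i=\sigma_i^{2q_{s_i}}$ for $i=1,3$. The same holds for $s_2$, which is conjugate to $s_1$. By Lemma~\ref{lem:edge},
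\[
G=\langle\sigma_1,\sigma_2,\sigma_3^k\rangle\subset P,\qquad k\in\{1,3\}.
\]
We have $\chi(G)=1$ by Lemma~\ref{lem:facts}, and $\chi(P)=2/24$ by (\ref{eq:euler}). So $G$ has index $12$ in $P$. In particular $k=3$.

\medskip\noindent
Consider the following affine transformations of $\F_3^2$:
\[
\sigma_1(x,y)=(x,\,y+x),\qquad \sigma_2(x,y)=(x-y,\,y),\qquad \sigma_3(x,y)=(x,\,y+x-1).
\]
The first two are the standard generators of ${\rm SL}_2(\F_3)$, and they satisfy the braid relation. The translation by $(1,0)$ conjugates $(\sigma_1,\sigma_2)$ to $(\sigma_3,\sigma_2)$, and $\sigma_1$ commutes with $\sigma_3$. The linear part of $\sigma_1\sigma_2\sigma_3$ has square $-1$, so this map has a fixed point and has order $4$. Thus these formulas define an action of $P$.

This action is transitive, because ${\rm SL}_2(\F_3)$ is transitive on the non-zero vectors and $\sigma_3$ moves the origin. The elements $\sigma_1$, $\sigma_2$ and $\sigma_3^3$ fix the origin. So $G$ lies in a subgroup of index $9$. This is a contradiction, since $9$ does not divide $12$.
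\end{proof}

\noindent
We now drop the standing assumptions of this section. By the classification of the connected graphs of spherical and affine type \cite{Bou}, Lemmas~\ref{lem:branch}--\ref{lem:G2} leave only $A_{d+1}$, $B_{d+1}$, $\widetilde A_d$, $\widetilde C_d$ and $D_4$. For each of these graphs, the central quotient is commensurable with one known mapping class group \cite{CC,LP}, and (M4) gives all the others. Together with Proposition~\ref{prop:red}, this proves the following.

\begin{proposition}\label{prop:final}
Under the hypotheses of Proposition~\ref{prop:red}, the pair $(\Gamma_0,\Sigma)$ is one of those listed in Theorem~\ref{thm:mcg}\,(4).
\end{proposition}

\noindent{\bf Proof of Theorem~\ref{thm:mcg}.}
Part (4) implies (1) by \cite{CC,LP} and (M4). Part (1) clearly implies (2) and (3).

Suppose that (2) or (3) holds. We apply the quasi-isometric rigidity of $\Mod(\Sigma)$ \cite{BKMM} or its measure equivalence rigidity \cite{Kid}. In both cases, a finite index subgroup $U$ of $\overline{A[\Gamma]}$ maps with finite kernel onto a finite index subgroup of $\Mod(\Sigma)$. We may assume that $U$ is normal and that its image is torsion-free. The kernel is then the set of torsion elements of $U$, so it is normal in $\overline{A[\Gamma]}$. Its preimage $N$ in $A[\Gamma]$ is negligible, and $A[\Gamma]/N$ is commensurable with $\Mod(\Sigma)$. Proposition~\ref{prop:final} gives (4). \qed

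\bigskip\noindent{\bf Proof of Corollary~\ref{cor:boundary}.}
Let $M$ be the pure mapping class group of the surface in Part (1). Capping the boundary components with punctured discs gives an epimorphism $M\to\PMod(\Sigma_{g,n+b})$ with central kernel.

Suppose that $A[\Gamma]$ is commensurable with $M$. Choose a finite index normal subgroup $U$ of $A[\Gamma]$ that is isomorphic to a finite index subgroup of $M$ with torsion-free image in $\PMod(\Sigma_{g,n+b})$. By (M2), this image is isomorphic to $U/Z(U)$. The group $N=Z(U)$ is normal in $A[\Gamma]$ and lies in $\VZ(A[\Gamma])$, so it is negligible. Part (1) now follows from Proposition~\ref{prop:final}.

\medskip\noindent
Apply this to the disc with $n+1$ punctures. If $A[\Gamma]$ is commensurable with $A[A_n]$, then $\Gamma$ is the union of a graph $\Gamma_0\in\{A_n,B_n,\widetilde A_{n-1},\widetilde C_{n-1}\}$ and of some isolated vertices. The rank of the virtual center is a commensurability invariant, so Lemma~\ref{lem:facts} shows that $Z(A[\Gamma])$ has rank $1$. This leaves the four graphs of Part (2).

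Conversely, if $\Gamma$ is connected of spherical type, then $A[\Gamma]$ is commensurable with $\overline{A[\Gamma]}\times\Z$ \cite[Section 3]{CP}. So the four groups are all commensurable with $\Mod(\Sigma_{0,n+2})\times\Z$. \qed

\end{document}
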